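\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\C}{\mathbb C}
\newcommand{\G}{\mathbb G}
\renewcommand{\O}{\mathcal O}
\newcommand{\an}{\mathrm{an}}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\gr}{gr}

\title{Schanuel's conjecture for the tilt of $\C_p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $\C_p^\flat$ be the tilt of $\C_p$, with its multiplicative map $x\mapsto x^\sharp$ to $\C_p$. We prove the full analogue of Schanuel's conjecture for the values of this map: if $x_1,\dots,x_n\in\C_p^\flat$ are multiplicatively independent, then the transcendence degree of the $x_i$ over $\F_p$ and that of the $x_i^\sharp$ over $\Q_p$ add up to at least $n$. We also prove the analogue of Zilber's exponential-algebraic closedness, up to translation by an algebraic point. The fields $\C_p$ and $\C_p^\flat$ thus behave like a Hrushovski fusion of two fields of different characteristics along their multiplicative groups.
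\end{abstract}

\section{Introduction}

Let $p$ be a prime, let $K$ be the completion of the maximal unramified extension of $\Q_p$, and let $\C_p$ be its completed algebraic closure. Fontaine's tilt $\C_p^\flat=\varprojlim_{y\mapsto y^p}\C_p$ is an algebraically closed field of characteristic $p$. Projection to the first term of the limit gives an exact sequence
\[0\longrightarrow \Z_p(1)\longrightarrow (\C_p^\flat)^\times\stackrel{\sharp}{\longrightarrow}\C_p^\times\longrightarrow 0,\]
which is a $p$-adic counterpart of the exponential sequence $0\to\Z(1)\to\C\to\C^\times\to0$. Scholze stresses in \cite[\S1]{Sch} that $\sharp$ is highly transcendental: the preimage of a variety is usually a kind of fractal, and one can only hope to approximate it by varieties. This leaves the problem of deciding which algebraic relations can hold exactly, and simultaneously, for a point $x$ and for its untilt $x^\sharp$.

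For the complex exponential, the expected answer is Schanuel's conjecture. It predicts that
\[\td(z_1,\dots,z_n,e^{z_1},\dots,e^{z_n}/\Q)\ge n\]
whenever $z_1,\dots,z_n$ are linearly independent over $\Q$, where $\td$ denotes transcendence degree. This is open already for $n=2$, although Ax \cite{Ax71} proved the version in which numbers are replaced by functions. In the tilting sequence the two fields have different characteristics, so the transcendence degree is replaced by a sum of two terms. Our main result is that the conjecture then holds for numbers.

\begin{thm}\label{thm:main}
Let $x_1,\dots,x_n\in(\C_p^\flat)^\times$ be multiplicatively independent.
\begin{enumerate}
\item[(1)] We have $\td(x_1,\dots,x_n/\F_p)+\td(x_1^\sharp,\dots,x_n^\sharp/K)\ge n$.
\item[(2)] We have $\td(x_1,\dots,x_n/\F_p)+\td(\log x_1^\sharp,\dots,\log x_n^\sharp/K)\ge n$, where $\log p=0$.
\end{enumerate}
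\end{thm}

The same inequalities follow with $\Q_p$ in place of $K$. If the $x_i^\sharp$ are all algebraic, then (1) is an equality. That case is accessible by Kummer theory, since an open subgroup of the Galois group moves each $x_i$ by an element of $\Z_p(1)$. There is no such description of the Galois action when the $x_i^\sharp$ are transcendental. We know of no published result in that case, and we have not seen the general statement formulated in print.

Just as Schanuel's conjecture would settle the algebraic independence of $e,e^e,e^{e^e},\dots$, theorem~\ref{thm:main} applies to numbers built by passing back and forth between the two fields.

\begin{cor}\label{cor:examples}~
\begin{enumerate}
\item[(1)] Let $\alpha_1,\dots,\alpha_r\in\overline{\Q}_p^\times$ be multiplicatively independent, and choose compatible systems of $p$-power roots of them. Let $f_1,\dots,f_s\in\Z[X_1,\dots,X_r]$ be such that $X_1,\dots,X_r,f_1,\dots,f_s$ are irreducible and pairwise non-associate modulo $p$. Then the $s$ numbers
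\[\lim_{m\to\infty}f_i\big(\alpha_1^{1/p^m},\dots,\alpha_r^{1/p^m}\big)^{p^m}\]
are algebraically independent over $K$.
\item[(2)] Let $t_0,t_1,\ldots\in\C_p^\flat$ and $y_1,y_2,\ldots\in\C_p$ satisfy
\[t_0^\sharp=p,\qquad y_m=(1+t_{m-1})^\sharp,\qquad t_m^\sharp=1+y_m\qquad(m\ge1).\]
Then the $t_m$ are algebraically independent over $\F_p$ and the $y_m$ are algebraically independent over $K$.
\end{enumerate}
\end{cor}

Write $\G=\G_m^n$. Theorem~\ref{thm:main}(1) says that if $V\subseteq\G$ is defined over $\overline K$, $W\subseteq\G$ is defined over $\overline{\F}_p$, and $\dim V+\dim W<n$, then every $x\in W$ with $x^\sharp\in V$ lies in a proper algebraic subgroup. Our second theorem produces solutions when no such dimension count forbids them. For a subtorus $T\subseteq\G$, let $V/T$ denote the Zariski closure of the image of $V$ in $\G/T$.

\begin{thm}\label{thm:closed}
Let $V\subseteq\G_{\C_p}$ and $W\subseteq\G_{\C_p^\flat}$ be irreducible locally closed subvarieties such that
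\begin{equation}\label{eq:rotund}
\dim(V/T)+\dim(W/T)\ge\dim(\G/T)\quad\text{for every subtorus }T\subseteq\G.
\end{equation}
Then the set $\{x^\sharp/y: x\in W(\C_p^\flat),\ y\in V(\C_p)\}$ has nonempty interior in $\G(\C_p)$. In particular, there are $x\in W(\C_p^\flat)$ and $\gamma\in\G(\overline{\Q})$ with $x^\sharp\in\gamma V$.
\end{thm}

\begin{rmk}
The closest earlier work on transcendence over $K$ is that of Howe and Klevdal \cite{HK2,HK3}. They compare the Hodge and Hodge--Tate periods on local Shimura varieties, prove a bi-analytic Ax--Lindemann theorem, and state an Ax--Schanuel conjecture. Both of their period domains live in characteristic zero, and we do not use their results.
\end{rmk}

\subsection{Fusions of fields}

Zilber \cite{Zil05} recognized Schanuel's conjecture as the positivity of a predimension in the sense of Hrushovski. He paired it with a second conjecture, exponential-algebraic closedness, according to which systems of equations that are not overdetermined have solutions. This led him to look for analytic prototypes of Hrushovski's other constructions. One of these is the fusion of two algebraically closed fields \cite{Hru}, which may have different characteristics, and it appears in \cite[\S4]{Zil04} as a structure with no analytic prototype.

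Theorems~\ref{thm:main} and \ref{thm:closed} show that the two corresponding properties do occur in nature if the fields are joined along their multiplicative groups instead of their underlying sets. Both hold for the homomorphism $(\C_p^\flat)^\times\to\C_p^\times/\overline K^\times$ induced by $\sharp$. The idea of working modulo a dense subgroup, so that closedness follows from an open mapping statement, comes from Kirby's blurred exponentiation \cite{Kir}.

Theorem~\ref{thm:closed} is weaker than the exact analogue of Zilber's conjecture in two ways. We do not show that the solutions can be chosen generic. We also do not know whether one can take $\gamma=1$ when neither $V$ nor $W$ lies in a coset of a proper subtorus.

\subsection{Overview of the proofs}

Ax's method uses derivations, but $\C_p^\flat$ is perfect and $\C_p$ has no nonzero continuous derivation. We use Frobenius as a magnifying glass instead. Let $W$ and $V$ be the Zariski loci of $x$ and $x^\sharp$, and let $E$ be the tangent space of $V$ at $x^\sharp$, translated to the identity. There are Galois conjugates $x'\ne x$ arbitrarily close to $x$, and we choose $j$ so that $v=(x'/x)^{1/p^j}$ is at roughly a fixed distance from $1$.

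Taking $p^j$th roots has very different effects on the two sides. In characteristic zero it divides logarithms by $p^j$, and so flattens $V$ onto $E$. In characteristic $p$ it preserves algebraic relations, and moves $x$ towards a point $\eta$ of a twist of $W$ whose reduction is generic. In an ultraproduct we obtain two distinct points $\eta$ and $\eta v$ on this twist, with $\log v^\sharp\in E$.

The point $\eta$ now behaves like a variable over the field of definition of $E$. The key step, theorem~\ref{thm:ax}, says that the group $\{v:\log v^\sharp\in E\}$ can meet a variety in excessive dimension only because of a subtorus, where dimension is measured by the Abhyankar rank of a valuation. We prove it by repeating the magnification. The subtorus it provides lets us prove theorem~\ref{thm:main} by induction on $n$.

For theorem~\ref{thm:closed}, the same argument shows that a suitable system of equations has a zero-dimensional solution set. Scholze's approximation lemma then shows that solutions survive small translations.

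\subsection{Structure of the paper}

In \S\ref{sec:fields} we collect what we need about valued fields, tilting and ultraproducts, and construct conjugates of a point at a prescribed small distance. In \S\ref{sec:subgroups} we prove theorem~\ref{thm:ax} and turn it into a criterion for the existence of a subtorus, proposition~\ref{prop:criterion}. Theorem~\ref{thm:main} and corollary~\ref{cor:examples} are deduced in \S\ref{sec:schanuel}, and theorem~\ref{thm:closed} in \S\ref{sec:closed}.

\section{Valued fields and tilting}\label{sec:fields}

This section sets up the valuation theory used later. Only lemma~\ref{lem:nearby} requires real work.

All absolute values are non-archimedean and real-valued, and all extensions are isometric. The letter $\Omega$, with or without decorations, denotes a complete algebraically closed extension of $\C_p$. We fix $\varpi\in\C_p^\flat$ with $\varpi^\sharp=p$. Operations on tuples are taken coordinatewise, and $\|\cdot\|$ is the maximum norm. The \emph{locus} of a tuple over an algebraically closed field $F$ is the smallest closed subvariety defined over $F$ which contains it.

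\subsection{Basic theory}

We use the following facts from \cite[\S3, \S5]{Sch}. For a fixed $\Omega_0$, the functor $\Omega\mapsto\Omega^\flat$ is an equivalence between the complete algebraically closed extensions of $\Omega_0$ and those of $\Omega_0^\flat$. The map $\sharp:\Omega^\flat\to\Omega$ is multiplicative and surjective, preserves absolute values, and induces an isomorphism $\O_{\Omega^\flat}/\varpi\cong\O_\Omega/p$. In particular $\Omega$ and $\Omega^\flat$ have the same value group and residue field. For $x,y\in\O_{\Omega^\flat}$ we have
\begin{equation}\label{eq:add}
(x+y)^\sharp\equiv\big((x^{1/p^m})^\sharp+(y^{1/p^m})^\sharp\big)^{p^m}\pmod{p^{m+1}}.
\end{equation}

\begin{defn}
Let $L/F$ be an extension of valued fields, with residue fields $\tilde L/\tilde F$.
\begin{enumerate}
\item[(1)] The \emph{rank} of $L/F$ is $\rk(L/F)=\td(\tilde L/\tilde F)+\dim_\Q\big((|L^\times|/|F^\times|)\otimes\Q\big)$.
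\item[(2)] For a finite tuple $u$ in $L$ we put $\rk(u/F)=\rk(F(u)/F)$. The \emph{transcendence defect} of $u$ is $D(u/F)=\td(u/F)-\rk(u/F)$.
\item[(3)] Two tuples $u,u'$ in extensions of $F$ are \emph{conjugate} over $F$ if $|Q(u)|=|Q(u')|$ for every polynomial $Q$ over $F$. Equivalently, they define the same point $[u]$ of Berkovich affine space over $F$.
\end{enumerate}
\end{defn}

The rank is additive in towers, and it is unaffected by algebraic extensions and by completion. Abhyankar's inequality says that $D\ge0$. Hence
\begin{equation}\label{eq:defect}
D(v/F)\le D(u,v/F)=D(u/F)+D(v/F(u)).
\end{equation}
A tuple $w$ in $\O_L$ has residues which are algebraically independent over $\tilde F$ if and only if $|\sum c_\alpha w^\alpha|=\max|c_\alpha|$ for all polynomials over $F$. We then call $w$ \emph{residually independent} over $F$.

\begin{lem}\label{lem:conjugate}
Let $\Omega_0\subseteq\Omega$, and let $u,u'$ be tuples in $\Omega^\flat$ which are conjugate over $\Omega_0^\flat$. Then there is an isometric $\Omega_0$-isomorphism between closed subfields of $\Omega$ which sends $u^\sharp$ to $u'^\sharp$.
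\end{lem}
\begin{proof}
The isometry $\Omega_0^\flat(u)\to\Omega_0^\flat(u')$ extends to the completed algebraic closures. Now apply the tilting equivalence.
\end{proof}

\subsection{Ultraproducts}\label{ssec:ultra}

Fix a nonprincipal ultrafilter on the positive integers. The \emph{ultraproduct} $L^*$ of a sequence of complete valued fields $L_i$ is the ring of bounded sequences, modulo those whose absolute values tend to $0$ along the ultrafilter. It is a complete valued field, and it is algebraically closed if the $L_i$ are. We write $\lim a_i$ for the class of $(a_i)$. A common subfield of the $L_i$ embeds diagonally in $L^*$.

If $F_i\subseteq L_i$ and $w_i\in L_i^d$ is residually independent over $F_i$ for each $i$, then $\lim w_i$ is residually independent over $F^*$. This is clear from the description by absolute values.

The next lemma is also a consequence of the bi-interpretation of Rideau-Kikuchi, Scanlon and Simon \cite{RSS}.

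\begin{lem}\label{lem:ultratilt}
Let $\Omega^*$ be the ultraproduct of fields $\Omega_i$. Then $(\Omega^*)^\flat$ is the ultraproduct of the $\Omega_i^\flat$, and $(\lim x_i)^\sharp=\lim x_i^\sharp$.
\end{lem}
\begin{proof}
Send $\lim x_i$ to the compatible system $\big(\lim_i(x_i^{1/p^m})^\sharp\big)_{m\ge0}$. This map is multiplicative and preserves absolute values. It is additive because (\ref{eq:add}) is uniform in the field. Its image is therefore a complete subfield, and it suffices to show that the image is dense.

Let $z\in\O_{(\Omega^*)^\flat}$ and $m\ge0$. As $\sharp$ is surjective for each $\Omega_i$, there is an $x$ in the image with $(x^{1/p^m})^\sharp=(z^{1/p^m})^\sharp$. Then $x^{1/p^m}\equiv z^{1/p^m}\pmod\varpi$, so that $|x-z|\le|p|^{p^m}$.
\end{proof}

Now let $L$ be a complete perfect field of characteristic $p$, let $L^*$ be its ultrapower, and let $j_i\to\infty$ be positive integers. We define a field embedding
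\begin{equation}\label{eq:sigma}
\sigma:L\longrightarrow L^*,\qquad \sigma(a)=\lim a^{1/p^{j_i}}.
\end{equation}
It satisfies $|\sigma(a)|=1$ for all $a\neq0$. This is a variant of the map used by Jahnke and Kartas \cite{JK} to embed the tilt in a residue field of an ultrapower.

\begin{lem}\label{lem:generic}
Let $F\subseteq L$ be a complete perfect subfield. If $t\in L^b$ is algebraically independent over $F$, then $\sigma(t)$ is residually independent over $F^*$.
\end{lem}
\begin{proof}
Fix finitely many exponents $\alpha$. All norms on a finite-dimensional $F$-vector space are equivalent, so there is $\kappa>0$ with $|\sum c_\alpha t^\alpha|\ge\kappa\max|c_\alpha|$ for all $c_\alpha\in F$. Hence
\[\Big|\sum c_\alpha t^{\alpha/p^j}\Big|=\Big|\sum c_\alpha^{p^j}t^\alpha\Big|^{1/p^j}\ge\kappa^{1/p^j}\max|c_\alpha|.\]
In the limit we get $|\sum c_\alpha\sigma(t)^\alpha|\ge\max|c_\alpha|$ for all $c_\alpha\in F^*$. The opposite inequality is clear.
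\end{proof}

\subsection{Nearby conjugates}

A point of rank $d$ should be thought of as varying in a $d$-dimensional family. We show that this family is visible at every sufficiently small scale.

\begin{lem}\label{lem:nearby}
Let $F\supseteq\C_p^\flat$ be complete and algebraically closed. Let $u\notin F^n$ be an $n$-tuple of elements of absolute value $1$ in an extension of $F$. Let $F_1$ be the completed algebraic closure of $F(u)$, and put $d=\max(1,\rk(u/F))$. Then for every sufficiently large $j$ there are a complete algebraically closed extension $L$ of $F_1$ and a tuple $v=1+\varpi w$, with $w\in\O_L^n$, such that
\begin{enumerate}
\item[(1)] $uv^{p^j}$ is conjugate to $u$ over $F$, and
\item[(2)] some $d$ coordinates of $w$ are residually independent over $F_1$.
\end{enumerate}
\end{lem}
\begin{proof}
We first find polynomials $g=(g_1,\dots,g_d)$ over $\O_F$ and a number $0<s<1$ with the following property: $g(u)$ is algebraically independent over $F$, and every tuple within distance $s$ of $g(u)$ is conjugate to $g(u)$ over $F$.

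If $\rk(u/F)=0$, take $g$ to be a coordinate with $g(u)\notin F$, and take $s$ smaller than the distance from $g(u)$ to $F$. This works because polynomials in one variable split over $F$.

If $\rk(u/F)=d$, consider the graded rings associated with the absolute value. The transcendence degree of $\gr F(u)$ over $\gr F$ is $d$, and each homogeneous element of $\gr F(u)$ is a quotient of leading forms of elements of $F[u]$. So there are $g_k\in\O_F[X]$ such that the leading forms of $g_1(u),\dots,g_d(u)$ are algebraically independent over $\gr F$. Any $s<\min|g_k(u)|$ then works, since a perturbation of size $s$ does not change these leading forms.

Let $j$ be so large that $a=\varpi^{p^j}$ satisfies $|a|\le s$. Consider the Berkovich closed unit polydisc over $F$ with $2n$ coordinates $(z,w)$. Let $\Sigma$ be the set of its points at which
\begin{enumerate}
\item[(i)] $z+aw$ is conjugate to $z$ over $F$, and
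\item[(ii)] some $d$ coordinates of $w$ are residually independent over $F(z)$.
\end{enumerate}
For each of the finitely many choices of coordinates, these conditions are equalities between continuous functions. Thus $\Sigma$ is compact.

We claim that $[u]$ lies in the image of $\Sigma$ under the projection to $z$. Granting this, take a point of $\Sigma$ over $[u]$, let $L$ be the completed algebraic closure of its residue field, and embed $F_1$ in $L$ so that $u=z$. Then $v=1+\varpi(w/u)^{1/p^j}$ has the required properties.

By compactness it suffices to show that the image of $\Sigma$ meets every neighborhood $N$ of $[u]$. We may assume that $N$ is given by finitely many inequalities $|Q|<|c|$ or $|Q|>|c|$, with $Q\in F[X]$ and $c\in F$. The theory of algebraically closed nontrivially valued fields is model complete \cite{Rob}. Hence there is a tuple $z$, \emph{algebraic} over $F(g(u))$, with
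\[\|z\|\le1,\qquad g(z)=g(u),\qquad [z]\in N.\]
Let $Z$ be the locus of $z$ over $F$. It has dimension $d$, and $g:Z\to\mathbb A^d$ is dominant and generically finite. Let $M$ be the completed algebraic closure of $F(z)$, and let $A$ be the connected component through $z$ of the affinoid space
\[Z_M^{\an}\cap\{X:\|X-z\|\le|a|\}.\]

On $A$ we have $\|g(X)-g(u)\|\le s$. The image of $A$ in $Z^{\an}$ therefore lies in the fiber of $g$ over $[g(u)]$. This fiber is finite, as it consists of the extensions of an absolute value from $F(g(u))$ to $F(z)$. Since $A$ is connected, all of its points map to $[z]$.

The closed immersion of $A$ in the polydisc $\|X-z\|\le|a|$ induces a finite map on reductions \cite[theorem~6.3.5/1]{BGR}, and the reduction of $A$ has dimension $d$. Choose a point of $A$ which reduces to the generic point of a $d$-dimensional component \cite[proposition~2.4.4]{Ber}. At this point, some $d$ coordinates of $w=(X-z)/a$ are residually independent over $M$. Then $(z,w)$ defines a point of $\Sigma$ over $[z]\in N$, as desired.
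\end{proof}

\section{Analytic subgroups of the tilted torus}\label{sec:subgroups}

Ax \cite{Ax72} showed that an analytic subgroup of a complex algebraic group meets a subvariety in the expected dimension unless an algebraic subgroup intervenes. In \S\ref{ssec:ax} we prove a statement of this kind for the subgroups of the tilted torus which are cut out by linear conditions on $\log u^\sharp$. For formal subgroups in characteristic $p$, which correspond to linear conditions defined over $\Q_p$, see the related work of Kowalski \cite{Kow}. In \S\ref{ssec:criterion} we put the result in the form used for both main theorems.

\subsection{Basic theory}

Subtori of $\G$ correspond to saturated sublattices of $\Z^n$, so we may speak of the same subtorus over any field. For a subtorus $T$, we identify $\G/T$ with a power of $\G_m$, and we write $q_T$ for the quotient map and $dq_T$ for its differential.

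\begin{defn}~
\begin{enumerate}
\item[(1)] Let $U(\Omega)=\{u\in\G(\Omega^\flat):\|u-1\|<1\}$. Let $\lambda:U(\Omega)\to\Omega^n=\Lie\G_\Omega$ be the homomorphism $\lambda(u)=\log u^\sharp$.
\item[(2)] For a linear subspace $E\subseteq\Omega^n$ and a subtorus $T$, put
\[e_E(T)=\dim(E+\Lie T)-\dim E=\dim T+\dim dq_T(E)-\dim E.\]
\item[(3)] Let $F$ be an algebraically closed field and let $u$ be a point of $\G$ over an extension of $F$. Then $T(u/F)$ is the subtorus cut out by the saturated lattice $\{m\in\Z^n:u^m\in F\}$.
\end{enumerate}
\end{defn}

Thus $T(u/F)$ is the smallest subtorus $T$ such that the locus of $u$ lies in a coset of $T$. If $T'\subseteq T$ and $\bar E=dq_{T'}(E)$, then
\begin{equation}\label{eq:e}
e_E(T)=e_E(T')+e_{\bar E}(T/T').
\end{equation}
If $\|v-1\|\le|p|$, then $v^\sharp\equiv1\pmod p$ and $\|\lambda(v)\|\le|p|$. The logarithm series converges uniformly on this region, so by lemma~\ref{lem:ultratilt} the map $\lambda$ commutes with ultralimits there.

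\begin{lem}\label{lem:pair}
Let $F$ be an algebraically closed valued field, and let $\eta,v$ be points of $\G$ over a valued extension. Let $Y$ be the locus of $\eta$ over $F$, and assume that $D(\eta/F)=0$ and $\eta v\in Y$. Put $T=T(v/F)$ and $b'=\td(v/F(\eta))$. Then
\[D(v/F)\le b'-\rk(v/F(\eta))\qquad\text{and}\qquad b'\le\dim Y-\dim(Y/T).\]
\end{lem}
\begin{proof}
The first inequality is (\ref{eq:defect}). For the second, note that $q_T(v)$ is defined over $F$. Hence $F_0=F(q_T(\eta v))$ equals $F(q_T(\eta))$. This field is contained in $F(\eta)$ and has transcendence degree $\dim(Y/T)$ over $F$. Therefore
\[b'=\td(\eta v/F(\eta))\le\td(\eta v/F_0)=\td(\eta v/F)-\dim(Y/T)\le\dim Y-\dim(Y/T).\qedhere\]
\end{proof}

\subsection{The defect inequality}\label{ssec:ax}

\begin{thm}\label{thm:ax}
Let $\Omega_0\subseteq\Omega$, let $F=\Omega_0^\flat$, and let $E\subseteq\Omega_0^n$ be a linear subspace. If $u\in U(\Omega)$ satisfies $\lambda(u)\in E\otimes\Omega$, then
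\[e_E(T(u/F))\le D(u/F).\]
\end{thm}
\begin{proof}
Let $Y$ be the locus of $u$ over $F$, and put $b=\dim Y$ and $T=T(u/F)$. We argue by induction on the triple $(n,\,D(u/F),\,n-b)$ in the lexicographic order, for all fields and subspaces at once.

\emph{Step 1: the case where $Y$ is a coset.} Here $b=\dim T$, so we must show that $\rk(u/F)\le\dim(E\cap\Lie T)$. The vector $dq_T(\lambda(u))=\lambda(q_T(u))$ is defined over $\Omega_0$. Thus $\lambda(u)$ lies in an affine subspace defined over $\Omega_0$ and parallel to $E\cap\Lie T$.

Let $\Omega_1\subseteq\Omega$ be the completed algebraic closure of $\Omega_0(\lambda(u))$. Then $\rk(\Omega_1/\Omega_0)\le\dim(E\cap\Lie T)$. For large $m$, the point $(u^\sharp)^{p^m}=\exp(p^m\lambda(u))$ is defined over $\Omega_1$, and hence so are all of its $p$-power roots. So $u$ is defined over $\Omega_1^\flat$, and
\[\rk(u/F)\le\rk(\Omega_1^\flat/\Omega_0^\flat)=\rk(\Omega_1/\Omega_0)\le\dim(E\cap\Lie T).\]
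From now on $Y$ is not a coset of a subtorus. In particular $b\ge1$.

\emph{Step 2: magnification.} Let $F_1$ and $d=\max(1,\rk(u/F))$ be as in lemma~\ref{lem:nearby}. Applying that lemma to a sequence $j_i\to\infty$ gives fields $L_i\supseteq F_1$ and tuples $v_i=1+\varpi w_i$ such that $u_i=uv_i^{p^{j_i}}$ is conjugate to $u$ over $F$. In particular $u_i\in Y$. By lemma~\ref{lem:conjugate}, applied in the untilt of $L_i$, the vector $\lambda(u_i)$ satisfies the linear equations defining $E$. So does $\lambda(v_i)=p^{-j_i}(\lambda(u_i)-\lambda(u))$.

Form the ultraproducts $F^*\subseteq F_1^*\subseteq L^*$. By lemma~\ref{lem:ultratilt} these are tilts of extensions of $\Omega_0$. Let $\sigma:F_1\to F_1^*$ be as in (\ref{eq:sigma}), and let $Y^\sigma$ be the base change of $Y$ along $\sigma:F\to F^*$. It is irreducible of dimension $b$, it is not a coset, and its image in each quotient torus has the same dimension as that of $Y$. Put
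\[\eta=\sigma(u),\qquad v=\lim v_i,\qquad\text{so that}\qquad \eta v=\lim u_i^{1/p^{j_i}}.\]
Taking $p^{j_i}$th roots of the equations of $Y$ shows that $\eta$ and $\eta v$ lie on $Y^\sigma$. By lemma~\ref{lem:generic} we have $\rk(\eta/F^*)\ge b$. Hence $Y^\sigma$ is the locus of $\eta$ over $F^*$, and $D(\eta/F^*)=0$.

The vector $\lambda(v)$ satisfies the equations defining $E$, and some $d$ coordinates of $(v-1)/\varpi$ are residually independent over $F_1^*\supseteq F^*(\eta)$. Put $T'=T(v/F^*)$ and $b'=\td(v/F^*(\eta))$. Lemma~\ref{lem:pair} gives
\begin{equation}\label{eq:step}
D(v/F^*)\le b'-d,\qquad b'\le b-\dim(Y/T').
\end{equation}
The torus $T'$ is nontrivial because $d\ge1$. It is contained in $T$ because $\eta$ and $\eta v$ lie in the same coset of $T$.

\emph{Step 3: the induction hypothesis applies to $v$.} If $b'<b$, then $D(v/F^*)<b-d\le D(u/F)$.

If $b'=b$, we still have $D(v/F^*)\le D(u/F)$, and we claim that $\td(v/F^*)>b$. In this case $(\eta,\eta v)$ is a generic point of $Y^\sigma\times Y^\sigma$, so the locus $Z$ of $v$ is the closure of $Y^\sigma\cdot(Y^\sigma)^{-1}$. If $Z$ had dimension $b$, it would equal $Y^\sigma y^{-1}$ for every $y\in Y^\sigma(F^*)$. Then $ZZ^{-1}\subseteq Z$, so $Z$ would be a subtorus and $Y^\sigma$ a coset of it. This proves the claim.

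In both cases the triple attached to $v$ is smaller than the one attached to $u$. With (\ref{eq:step}) we get
\begin{equation}\label{eq:fiber}
e_E(T')\le D(v/F^*)\le b-\dim(Y/T')-d.
\end{equation}

\emph{Step 4: passage to the quotient.} Let $\bar u=q_{T'}(u)$ and $\bar E=dq_{T'}(E)$. Then $\lambda(\bar u)\in\bar E\otimes\Omega$ and $T(\bar u/F)=T/T'$. Since $\dim(\G/T')<n$, the induction hypothesis gives
\[e_{\bar E}(T/T')\le D(\bar u/F)\le\dim(Y/T').\]
Adding this to (\ref{eq:fiber}) and using (\ref{eq:e}), we obtain $e_E(T)\le b-d\le D(u/F)$.
\end{proof}

\subsection{Constructing subtori}\label{ssec:criterion}

We now return to points defined over $\C_p^\flat$. Such a point has rank zero over $\C_p^\flat$, but one magnification turns it into a point to which lemma~\ref{lem:pair} applies.

\begin{prop}\label{prop:criterion}
Let $k\subseteq\C_p^\flat$ be an algebraically closed subfield of finite transcendence degree over $\F_p$. Let $x\in\G(\C_p^\flat)$ have locus $W$ over $k$, and let $E\subseteq\C_p^n$ be a linear subspace. Suppose given fields $\Omega_i\subseteq\Omega_i'$, points $x_i\in W(\Omega_i^\flat)$ and $v_i\in U(\Omega_i')$, and positive integers $j_i\to\infty$, such that
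\begin{enumerate}
\item[(i)] $\|x_i/x-1\|\to0$ and $x_iv_i^{p^{j_i}}\in W$;
\item[(ii)] $|p|^p\le\|v_i-1\|\le|p|$;
\item[(iii)] $|\ell(\lambda(v_i))|\to0$ for every linear form $\ell$ over $\C_p$ which vanishes on $E$.
\end{enumerate}
Then there is a nontrivial subtorus $T$ with
\[e_E(T)\le\dim W-\dim(W/T).\]
If moreover, for each $i$, some coordinate of $(v_i-1)/\varpi$ is residually independent over $\Omega_i^\flat$, then $T$ can be chosen so that the inequality is strict.
\end{prop}
\begin{proof}
Let $M^*\subseteq L^*$ be the ultraproducts of the $\Omega_i^\flat$ and of the $(\Omega_i')^\flat$. Define $\sigma:k\to M^*$ by (\ref{eq:sigma}), and put $\eta=\lim x_i^{1/p^{j_i}}$ and $v=\lim v_i$. By (i), both $\eta$ and $\eta v$ lie on $W^\sigma$. By (ii), we have $0<\|v-1\|<1$. By (iii), the vector $\lambda(v)$ satisfies the equations defining $E$.

Let $Q$ be a Laurent polynomial over $k$ with $Q(x)\ne0$. Then $|Q(x_i)|=|Q(x)|$ for large $i$, and so $|Q^\sigma(\eta)|=1$. It follows that $\sigma(k)(\eta)$ is a trivially valued copy of $k(x)$, and therefore embeds in the residue field of $M^*$.

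Let $F\subseteq M^*$ be the completed algebraic closure of the compositum of $\C_p^\flat$ and $\sigma(k)$. It is the tilt of a field $\Omega_0$. The residue field of $\C_p^\flat$ is algebraic over $\F_p$, so
\[\rk(F(\eta)/\C_p^\flat)\ge\td(k/\F_p)+\dim W,\qquad\text{while}\qquad\rk(F/\C_p^\flat)\le\td(k/\F_p).\]
Thus $\rk(\eta/F)\ge\dim W$. So $W^\sigma$ is the locus of $\eta$ over $F$, and $D(\eta/F)=0$.

Suppose that $v\notin\G(F)$. Then $T=T(v/F)$ is nontrivial, and theorem~\ref{thm:ax} and lemma~\ref{lem:pair} give
\[e_E(T)\le D(v/F)\le\dim W-\dim(W/T)-\rk(v/F(\eta)).\]
Under the additional hypothesis, a coordinate of $(v-1)/\varpi$ is residually independent over $M^*\supseteq F(\eta)$. We are then in this case, with $\rk(v/F(\eta))\ge1$.

Suppose finally that $v\in\G(F)$. Then $W^\sigma v=W^\sigma$. A principal unit other than $1$ in a field of characteristic $p$ has infinite order, so the stabilizer of $W^\sigma$ contains a nontrivial subtorus $T$. For this subtorus, $\dim W-\dim(W/T)=\dim T\ge e_E(T)$.
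\end{proof}

Condition (iii) will be checked with Taylor's formula. For a Laurent polynomial $P$ and a point $y$ of $\G$, let $dP_y$ be the linear form $z\mapsto\sum_kz_k\,y_k\frac{\partial P}{\partial X_k}(y)$. The \emph{logarithmic tangent space} of a subvariety at $y$ is the common kernel of the $dP_y$, for $P$ vanishing on the subvariety.

\begin{lem}\label{lem:taylor}
Let $P$ be a Laurent polynomial over $\C_p$ and let $y\in\G(\C_p)$. There is a constant $\kappa$ with the following property. Let $j\ge1$, and let $y'\in\G(\Omega)$ and $v\in U(\Omega)$ satisfy $\|y'/y-1\|<1$ and $\|v-1\|\le|p|$. If $P$ vanishes at $y'$ and at $y'(v^\sharp)^{p^j}$, then
\[|dP_y(\lambda(v))|\le\kappa\max\big(|p|^j,\|y'/y-1\|\big).\]
\end{lem}
\begin{proof}
Put $z=p^j\lambda(v)$. Since $(v^\sharp)^{p^j}\equiv1\pmod{p^{j+1}}$, we have $(v^\sharp)^{p^j}=\exp(z)$. Now
\[0=P(y'\exp z)-P(y')=dP_{y'}(z)+O(\|z\|^2),\]
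with an implied constant depending only on $P$ and $y$. Divide by $p^j$, and use that the coefficients of $dP_{y'}-dP_y$ are $O(\|y'/y-1\|)$.
\end{proof}

\section{The Schanuel inequality}\label{sec:schanuel}

In this section we prove theorem~\ref{thm:main} by applying proposition~\ref{prop:criterion} to Galois conjugates, and then deduce corollary~\ref{cor:examples}.

\subsection{Galois orbits}

Let $K'/K$ be a finite extension. The group $G_{K'}=\Gal(\overline K/K')$ acts continuously and isometrically on $\C_p$ and on $\C_p^\flat$. The action commutes with $\sharp$ and with $\log$, and it is trivial on $\overline{\F}_p\subseteq\C_p^\flat$.

\begin{lem}\label{lem:orbit}
If $x\in\G(\C_p^\flat)$ is not a torsion point, then $x$ is not isolated in its $G_{K'}$-orbit.
\end{lem}
\begin{proof}
The orbit is compact and homogeneous, so if $x$ is isolated then the orbit is finite. In that case $x$ is fixed by $G_{K''}$ for a finite extension $K''/K'$. By the Ax--Sen--Tate theorem \cite{Ax70}, the fixed field of $G_{K''}$ in $\C_p$ is $K''$. Hence all coordinates of all the points $(x^{1/p^m})^\sharp$ lie in $\bigcap_r(K''^\times)^{p^r}$. This intersection is the group of roots of unity of order prime to $p$. It follows that $x$ is torsion.
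\end{proof}

\begin{proof}[Proof of theorem~\ref{thm:main}]
We prove (1) by induction on $n$, the case $n=0$ being empty. Let $n\ge1$, and put $x=(x_1,\dots,x_n)$ and $y=x^\sharp$. Let $W$ be the locus of $x$ over $\overline{\F}_p$. Let $V$ be the locus of $y$ over $\overline K$, and let $K'$ be a finite extension of $K$ over which $V$ is defined.

Let $E\subseteq\C_p^n$ be the logarithmic tangent space of $V$ at $y$. Since $y$ is a generic point and the characteristic is zero, generic smoothness gives $\dim dq_T(E)=\dim(V/T)$ for every subtorus $T$, including the trivial one. Thus
\begin{equation}\label{eq:tangent}
e_E(T)=\dim T+\dim(V/T)-\dim V.
\end{equation}

By lemma~\ref{lem:orbit} there are $g_i\in G_{K'}$ such that the numbers $s_i=\|g_ix/x-1\|$ are nonzero and tend to $0$. After discarding finitely many terms, choose positive integers $j_i\to\infty$ with $|p|^p\le s_i^{1/p^{j_i}}\le|p|$, and put
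\[v_i=(g_ix/x)^{1/p^{j_i}}.\]
We apply proposition~\ref{prop:criterion} with $k=\overline{\F}_p$, with all fields equal to $\C_p$, and with the constant sequence of points $x$. Condition (i) holds because $g_ix\in W$. Condition (ii) holds because $\|v_i-1\|=s_i^{1/p^{j_i}}$. Both $y$ and $y(v_i^\sharp)^{p^{j_i}}=g_iy$ lie on $V$, so lemma~\ref{lem:taylor} gives $dP_y(\lambda(v_i))\to0$ for every $P$ in the ideal of $V$. This is condition (iii).

We obtain a nontrivial subtorus $T$ with $e_E(T)\le\dim W-\dim(W/T)$. By (\ref{eq:tangent}), this says that
\[\dim W+\dim V\ge\dim T+\dim(W/T)+\dim(V/T).\]
The $n-\dim T$ coordinates of $q_T(x)$ are multiplicatively independent. The varieties $W/T$ and $V/T$ are the loci of $q_T(x)$ and of $q_T(x)^\sharp=q_T(y)$. By the induction hypothesis, the right-hand side is therefore at least $n$.

For (2), take $V\subseteq\mathbb A^n$ to be the locus of $z=\log x^\sharp$ over $\overline K$, and take $E$ to be its ordinary tangent space at $z$. Replace $V/T$ by the locus of $dq_T(z)=\log q_T(x)^\sharp$, so that (\ref{eq:tangent}) remains true. We have $g_iz=z+p^{j_i}\lambda(v_i)$, so (iii) follows from the usual Taylor expansion at $z$. The rest of the argument is unchanged.
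\end{proof}

\subsection{Algebraically independent untilts}

\begin{proof}[Proof of corollary~\ref{cor:examples}]
For (1), the chosen roots define elements $t_1,\dots,t_r\in\C_p^\flat$ with $t_k^\sharp=\alpha_k$. These are multiplicatively independent and have algebraic untilts. By theorem~\ref{thm:main} they are algebraically independent over $\F_p$. Unique factorization now shows that $t_1,\dots,t_r,f_1(t),\dots,f_s(t)$ are multiplicatively independent. These $r+s$ elements generate a field of transcendence degree $r$, so theorem~\ref{thm:main} shows that the $f_i(t)^\sharp$ are algebraically independent over $K$. They are the limits in the statement, because $(f_i(t)^{1/p^m})^\sharp\equiv f_i(\alpha^{1/p^m})\pmod p$.

For (2), the element $t_0$ is transcendental since $0<|t_0|<1$. Suppose that $t_0,\dots,t_{m-1}$ are algebraically independent. Then the $2m$ elements $t_k,1+t_k$ with $k<m$ are multiplicatively independent, and they generate a field of transcendence degree $m$. Their untilts lie in $K(y_1,\dots,y_m)$, so $y_1,\dots,y_m$ are algebraically independent over $K$.

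Now adjoin $t_m$ to this list. The untilts of the resulting $2m+1$ elements are $p$ and the $y_k,1+y_k$ with $1\le k\le m$. These are multiplicatively independent and have transcendence degree $m$ over $K$. By theorem~\ref{thm:main} we get $\td(t_0,\dots,t_m/\F_p)\ge m+1$, which completes the induction.
\end{proof}

\section{Existential closedness}\label{sec:closed}

In this section we prove theorem~\ref{thm:closed}. In \S\ref{ssec:rouche} we show that a zero-dimensional system of perfectoid equations remains solvable after a small perturbation. In \S\ref{ssec:open} we use proposition~\ref{prop:criterion} to produce such a system.

\subsection{Persistence of zeros}\label{ssec:rouche}

Let $B$ be the Berkovich closed unit polydisc of dimension $b\ge1$ over $\C_p^\flat$, with coordinates $z$. Let $R=\C_p^\flat\langle z^{1/p^\infty}\rangle$, and let $R^\sharp$ be its untilt over $\C_p$. A point of $B$ gives a map $R\to\Omega^\flat$ for some $\Omega$, and hence a map $R^\sharp\to\Omega$. In this way each $\Phi\in(R^\sharp)^b$ defines a real-valued function $\|\Phi\|$ on $B$.

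Scholze's approximation lemma \cite[corollary~6.7(i)]{Sch} implies that for $f\in R^\sharp$ and $\delta>0$ there is $g\in R$ with $\max(|f|,\delta)=\max(|g|,\delta)$ on $B$. We may truncate $g$ and raise it to a power of $p$. Thus for each $\Phi$ and $\delta>0$ there are an integer $N$ and a $b$-tuple $g$ of polynomials in $z$ such that
\begin{equation}\label{eq:approx}
\max(\|\Phi\|,\delta)=\max(\|g\|^{1/p^N},\delta)\quad\text{on }B.
\end{equation}
In particular, $\|\Phi\|$ is continuous.

\begin{lem}\label{lem:rouche}
Let $\Phi\in(R^\sharp)^b$ vanish at $0$, and suppose that all of its zeros in $B$ are $\C_p^\flat$-rational. Then there is $\varepsilon>0$ such that every $\Psi\in(R^\sharp)^b$ with $\|\Psi-\Phi\|\le\varepsilon$ on $B$ has a zero in $B$.
\end{lem}
\begin{proof}
The zero set of $\Phi$ is compact, and on rational points the Berkovich topology is the metric topology. The function $\|z\|$ is locally constant away from $0$, so the values it takes on the zero set can accumulate only at $0$. Choose $\rho\in p^\Q$, $\rho<1$, which is not one of these values. The set $S=\{\|z\|=\rho\}\subseteq B$ is compact, so there is $\varepsilon\in p^\Q$ with $\|\Phi\|>\varepsilon$ on $S$.

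Let $\|\Psi-\Phi\|\le\varepsilon$ and $0<\delta<\varepsilon$, and choose $g$ and $N$ as in (\ref{eq:approx}) for $\Psi$. Then
\[A=\{\|z\|\le\rho,\ \|\Psi\|\le\varepsilon\}=\{\|z\|\le\rho,\ \|g\|\le\varepsilon^{p^N}\}\]
is an affinoid domain which contains $0$ and does not meet $S$.

The map $(z,g)$ is a closed immersion of $A$ in the product of the polydiscs of radii $\rho$ and $\varepsilon^{p^N}$, so it is finite on reductions. Its first component is zero on reductions, because $\|z\|<\rho$ on $A$. Hence $g$ alone is finite on reductions. By \cite[theorem~6.3.5/1]{BGR}, the map $g$ from $A$ to the polydisc of radius $\varepsilon^{p^N}$ is finite. Both spaces have dimension $b$, so it is surjective. In particular $g$ has a zero in $A$, and there $\|\Psi\|\le\delta$. As $\delta$ was arbitrary and $B$ is compact, $\Psi$ has a zero.
\end{proof}

\subsection{Openness of the set of quotients}\label{ssec:open}

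\begin{proof}[Proof of theorem~\ref{thm:closed}]
Put $b=\dim W$. If $b=0$, then $V$ is open in $\G$ and the result is clear. So let $b\ge1$.

\emph{Step 1: reduction to $b$ equations.} Choose $y_0\in V(\C_p)$ generic over a countable algebraically closed field of definition of $V$. Then $V$ is smooth at $y_0$, and its logarithmic tangent space $E_0$ satisfies $\dim dq_T(E_0)=\dim(V/T)$ for all $T$. By (\ref{eq:rotund}) we have $\dim E_0\ge n-b$. There are only countably many subtori, so we can choose a subspace $E\subseteq E_0$ of dimension $n-b$ such that
\[\dim dq_T(E)=\min\big(n-b,\ \dim(V/T)\big)\quad\text{for all }T.\]
Both terms of the minimum are at least $\dim(\G/T)-\dim(W/T)$. For the first this holds because $b\le\dim(W/T)+\dim T$, and for the second it is (\ref{eq:rotund}). Therefore
\begin{equation}\label{eq:star}
e_E(T)\ge\dim W-\dim(W/T)\quad\text{for all }T.
\end{equation}

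Cutting $V$ by a suitable affine linear space gives a subvariety which is smooth at $y_0$ with logarithmic tangent space $E$. So there is a $b$-tuple $P$ of Laurent polynomials over $\C_p$ such that $P(y_0)=0$, the kernel of $dP_{y_0}$ is $E$, and every zero of $P$ close enough to $y_0$ lies on $V$.

Let $k\subseteq\C_p^\flat$ be an algebraically closed field of definition of $W$ of finite transcendence degree. Choose $x_0\in W(\C_p^\flat)$ generic over $k$. It is a smooth point of $W$.

\emph{Step 2: nearby solutions are rational.} We claim that there is $0<r<1$ with the following property. If $c\in\G(\C_p)$ and $u\in U(\Omega)$ satisfy
\[\|c-1\|\le r,\qquad\|u-1\|\le r,\qquad x_0u\in W,\qquad P(y_0c\,u^\sharp)=0,\]
then $u$ is defined over $\C_p^\flat$.

If not, there are such pairs $(c_i,u_i)$ with $\|c_i-1\|\to0$ and $\|u_i-1\|\to0$, and with no $u_i$ defined over $\C_p^\flat$. Let $\Omega_i^\flat$ be the completed algebraic closure of $\C_p^\flat(u_i)$. Lemma~\ref{lem:nearby} gives integers $j_i\ge i$ and tuples $v_i=1+\varpi w_i$ in extensions of $\Omega_i^\flat$ such that $u_iv_i^{p^{j_i}}$ is conjugate to $u_i$ over $\C_p^\flat$, and such that a coordinate of $w_i$ is residually independent over $\Omega_i^\flat$. In particular $\|v_i-1\|=|p|$ and $x_0u_iv_i^{p^{j_i}}\in W$.

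Put $y_i=y_0c_iu_i^\sharp$, so that $\|y_i/y_0-1\|\to0$. By lemma~\ref{lem:conjugate}, $P$ vanishes at $y_i(v_i^\sharp)^{p^{j_i}}$ as well as at $y_i$. Lemma~\ref{lem:taylor} then gives $\|dP_{y_0}(\lambda(v_i))\|\to0$. So the strict form of proposition~\ref{prop:criterion} applies to $x_0$, the points $x_0u_i$, and the $v_i$. It yields a subtorus with $e_E(T)<\dim W-\dim(W/T)$, contradicting (\ref{eq:star}). This proves the claim.

After shrinking $r$, we may also assume that $y_0c\,u^\sharp\in V$ for all such pairs $(c,u)$.

\emph{Step 3: perturbation.} Choose an isomorphism $\iota$ from $B$ onto an affinoid neighborhood of $x_0$ in $W^{\an}$, such that $\iota(0)=x_0$ and $\|\iota/x_0-1\|\le r$ on $B$. The coordinates of $\iota/x_0$ are units of $R$. For $\|c-1\|\le r$ we may therefore define
\[\Phi_c=P\big(y_0c\,(\iota/x_0)^\sharp\big)\in(R^\sharp)^b.\]
By step 2, all zeros of all the $\Phi_c$ are rational. Moreover $\Phi_1(0)=0$, and $\Phi_c\to\Phi_1$ uniformly as $c\to1$.

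By lemma~\ref{lem:rouche}, for every $c$ close to $1$ the tuple $\Phi_c$ has a zero $z$, which is rational. Then $x=\iota(z)$ lies in $W(\C_p^\flat)$, the point $y=y_0c\,(x/x_0)^\sharp$ lies in $V(\C_p)$, and
\[x^\sharp/y=c^{-1}x_0^\sharp/y_0.\]
These points fill a neighborhood of $x_0^\sharp/y_0$. The last assertion of the theorem follows because $\overline{\Q}$ is dense in $\C_p$.
\end{proof}

\end{document}
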